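# The Monotone Diameters of Two-Commodity Flow Polytopes exceed the Hirsch Bound by a Polynomial Factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** The diameter of a network-flow polytope is linear in the size of the network. We show that the paths open to the simplex method obey no such bound when two commodities share the network. For some $\epsilon>0$ there are networks with $m$ arcs in which every improving path from a given vertex to the optimum has at least $m^{1+\epsilon}$ steps. So no pivot rule gets by with an almost linear number of pivots, even on $0,\pm1$-matrices.

## 1 Introduction

The simplex method walks on the graph of a polytope and improves a linear objective function in each step. Such a path is *monotone*. The *monotone diameter* of a polytope is the length of a shortest monotone path from a vertex to the optimum, maximized over all vertices and all objectives that are nonconstant on every edge. It is a lower bound on the worst-case number of pivots for all pivot rules at once. In contrast, the classical exponential examples defeat single rules or restricted classes of rules [1, 8, 12].

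Hirsch conjectured that a $d$-dimensional polyhedron with $n$ facets has diameter at most $n-d$. This was disproved by Klee and Walkup for unbounded polyhedra [13], by Todd for monotone paths [15], and by Santos for polytopes [14], each time by a constant factor. Kalai proved a quasi-polynomial upper bound on the monotone diameter [11]. Black found lattice polytopes whose monotone diameter is exponential in the dimension [2], and Black and Xue proved lower bounds for the special class of coherent paths [3].

For optimization, it matters which bounds survive on structured problems. Borgwardt, De Loera and Finhold proved that all network-flow polytopes satisfy the Hirsch conjecture [4]. We consider the next class of flow problems. For two commodities on $m$ arcs, the Hirsch bound is at most $3m$.

**Theorem 1.** *There is an $\epsilon>0$ such that, for infinitely many $m$, some two-commodity flow polytope of a network with $m$ arcs has monotone diameter at least $m^{1+\epsilon}$.*

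We derive this from a construction of polytopes with short descriptions. The *length* of an integer matrix is its number of rows and columns plus the total number of binary digits of its nonzero entries. Logarithms are binary.

**Theorem 2.** *There is an integer $c$ such that for all integers $L\ge1$ and $M\ge2$ there is a simple polytope $P=\{z: Az\ge b\}$, with $A$ integral and $b$ rational, for which*

1. *$A$ has at most $c\,(984312^L+L\,126^LM)$ rows,*
2. *$A$ has length at most $(2^L\log M)^c+cL\,126^LM\log M$,*
3. *the monotone diameter of $P$ is at least $(145^L/2-2\cdot126^L)(M-1)$.*

For $M=7812^L$ and large $L$, these polytopes have $n$ facets and monotone diameter at least $n^{1.01}$, because $(145/126)^{100}>1.2\cdot10^6$.

Chen and Wiebe [5] report that OpenAI has announced polytopes whose diameter exceeds every fixed power of the number of facets. We have not seen that manuscript and use nothing from it. For unrestricted coefficients it supersedes the bound $n^{1.01}$. Our contribution is to obtain a power law together with the size bound in part 2, which is what flow polytopes require. The statement reported in [5] gives no such size bound. If those polytopes do have matrices of polynomial length, then Lemma 1 below turns them into a result stronger than Theorem 1.

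In Section 2 we deduce Theorem 1 from Theorem 2. Section 3 describes the construction, and Section 4 proves that it works.

## 2 Background and How Theorem 2 implies Theorem 1

Consider a network with node-arc incidence matrix $\Phi$, finite capacities $\kappa$, and excess vectors $b^1,b^2$. Its *two-commodity flow polytope* is
$$\{(x^1,x^2)\ge0:\ \Phi x^1=b^1,\ \Phi x^2=b^2,\ x^1+x^2\le\kappa\}.$$
Objectives are always minimized.

The next lemma follows Itai's reduction of linear programming to two-commodity flow [10]; see also [6, 7]. We include the proof because we need both linear size and an isomorphism.

**Lemma 1.** *A rational polytope $P=\{z:Az\ge b\}$, with $A$ integral of length $\Lambda$, is affinely isomorphic to a face of a two-commodity flow polytope with $O(\Lambda)$ arcs.*

*Proof.* Translate $P$ into the nonnegative orthant and add slack variables. Introduce $z_{j,i}=2^iz_j$ through the equations $z_{j,i+1}-z_{j,i}-z_{j,i}=0$, and expand the entries of $A$ in binary. This gives equations with $O(\Lambda)$ terms in total. Each term is plus or minus a nonnegative variable, and all variables are bounded by some number $\bar\kappa$.

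Take one node per equation, whose excess for commodity 1 is the right-hand side, and a hub that balances these excesses. For each term, join its node to the hub by a directed path of three arcs, oriented according to the sign. For each variable, add arcs that link the middle arcs of its terms into a directed cycle. Let all capacities be $\bar\kappa$, and let $b^2=0$.

Consider the face on which $x^1$ vanishes on the linking arcs, $x^2$ vanishes off the cycles, and all middle arcs are saturated. The cycles are node-disjoint, so $x^2$ is constant on each. Hence $x^1$ takes one value on all terms of a variable, and flow conservation for $x^1$ is the given system. ∎

**Proof of Theorem 1.** The monotone diameter of a polytope is at least that of any face. Indeed, add to the objective a large multiple of the slacks that define the face, and perturb slightly. Then no improving edge leaves the face.

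Apply Theorem 2 with $M=2^{2cL}$, and then Lemma 1. For large $L$ the network has $m=O(L^2\,126^LM)\le2^{(2c+8)L}$ arcs. Its monotone diameter is at least $145^LM/4\ge1.1^Lm$. ∎

## 3 Construction to prove Theorem 2

The construction rests on the following principle.

> *Build a small polytope $Q$ whose monotone paths must enter and leave the same few faces again and again. Then attach polygons to these faces so that each visit costs $M-1$ steps.*

The polygons add to the number of facets once, but they are traversed many times. We proceed in four steps.

### Step 1: A layer family

We use a variant of the connected layer families of Eisenbrand, Hähnle, Razborov and Rothvoß [9]. A *layer family* on $k$ symbols is a sequence $\mathcal L_1,\dots,\mathcal L_K$ of pairwise disjoint, nonempty collections of nonempty subsets of $\{1,\dots,k\}$ with the following property.

**(L)** If $S\in\mathcal L_j$ and $S'$ is in a later layer, then some set in $\mathcal L_{j+1}$ contains $S\cap S'$.

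**Lemma 2.** *For every $L\ge 0$ there is a layer family with $k=126^L$ symbols, $K=145^L$ layers and $Z=7812^L$ sets, in which every layer has at most $k$ sets.*

*Proof.* We first list 145 directed graphs on 126 points with these properties:

- every pair of points carries at most one arc in total;
- the graphs in which a point occurs are consecutive, and in each of them it is the tail of exactly one arc.

Take two copies $X,Y$ of $\{1,\dots,63\}$. For each $a\le63$ that is not a power of two, in increasing order, let $e$ be the power of two with $e<a<2e$. On $\{1,\dots,a\}\subseteq X$ take the arcs $a\to a-e$, $\ a-e\to e$, and $v\to a$ for all $v<a$ with $v\neq a-e$. These are 57 graphs with 1953 arcs. No pair is repeated: a pair with larger element $a$ occurs only in graph $a$, and $\{a-e,e\}$ determines $a$.

Next, for $i=1,\dots,31$, send every point $v$ of either copy to the point $v+i\pmod{63}$ of the other copy. Finally, repeat the first 57 graphs on $Y$ in reverse order. In total there are $2\cdot1953+31\cdot126=7812$ arcs.

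For $L=0$ take one layer containing one singleton. Given a family on a symbol set $\Omega$, form a new one on $(X\cup Y)\times\Omega$. Its layers are indexed lexicographically by a graph $g$ and an old layer $j$. Layer $(g,j)$ consists of the sets
$$(\{v\}\times\Omega)\cup(\{w\}\times S),\qquad v\to w\text{ in }g,\quad S\in\mathcal L_j.$$
Such a set determines $\{v,w\}$, hence the arc, $g$ and $S$. So the layers are disjoint.

To check (L), take two sets in different layers. If they come from the same arc, use (L) for the old family. Otherwise their intersection is empty or lies in $\{v\}\times\Omega$ for a point $v$ common to both arcs. This point is a tail in both graphs and in all graphs between them. Thus the next layer has a set containing $\{v\}\times\Omega$. ∎

Fix such a family with $L\ge1$, and number its sets $S_1,\dots,S_Z$ layer by layer. Let $x$ be an index in layer $j$.

- $F(x)$ is the set of indices in layer $j+1$.
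- The indices after $x$ in layers $j$ and $j+1$ are *near* $x$, and all later ones are *far*.
- For each far $z$, fix $\varphi(x,z)\in F(x)$ with $S_x\cap S_z\subseteq S_{\varphi(x,z)}$.

### Step 2: A cone

For $u\in\mathbb R^Z$ let $U_j$ be the sum of the coordinates in layer $j$, and let $U_{<j}$ and $U_{>j}$ be the sums over all earlier and all later layers. For a symbol $p$ put
$$m_p(u)=\sum_{x:\ p\notin S_x}u_x.$$
Let $\theta=Z^{-4}$, $\varepsilon_x=Z^{-40x}$ and $\delta_x=Z^{-20}\varepsilon_x$. With $e_x$ the unit vectors, define
$$a_x=e_x-\theta\sum_{\phi\in F(x)}e_\phi,\qquad
g_{x,\phi}(u)=u_\phi+\varepsilon_x\sum_{z:\ \varphi(x,z)=\phi}u_z+\delta_x\sum_{z\text{ far}}u_z .$$
Starting from $C_{Z+1}=\{0\}$, set
$$C_x=\{u\in C_{x+1}+\mathbb R_+a_x:\ g_{x,\phi}(u)\ge0\text{ for all }\phi\in F(x),\ \ m_p(u)\ge0\text{ for all }p\}.$$
Let $C=C_1$. Each step adds at most $3k$ inequalities.

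### Step 3: The polytope $Q$

For a small $\eta>0$, let $Q$ consist of all $q=(u,y)\in C\times\mathbb R^K$ with
$$-U_{<j}\le y_j\le U_j+\eta U_{>j}\quad(1\le j\le K),\qquad \sum_j\big(\eta^{4j-2}y_j+\eta^{4j}U_j\big)=1.\tag{1}$$
The gap between the two bounds on $y_j$ is positive at every $a_x$. So is the sum in (1), when each $y_j$ is replaced by its lower bound. Since $C\subseteq\operatorname{cone}(a_1,\dots,a_Z)$, both are positive on $C\setminus\{0\}$. Hence $Q$ is a polytope, and combinatorially it is the product of a cross-section of $C$ with a cube.

For $x$ in layer $j$ we single out two vertices, given up to scaling:

- $v_x^+$ has $u=e_x$, $y_j=1$, and all other $y_i=0$;
- $v_x^-$ has $u=e_x$ and $y=0$.

They are adjacent, and $m_p$ vanishes on the edge between them exactly if $p\in S_x$.

### Step 4: The polygons

Let $h=\lceil\log(Z+1)\rceil$. Each symbol owns $h$ polygons, and each polygon carries a bit. We schedule $N=kZ$ *switches*, numbered $1,\dots,N$. Layer $j$ receives $|\mathcal L_j|$ consecutive *rounds*, and a round consists of one switch for each symbol. A switch of $p$ flips the bit of one polygon of $p$. We follow a Gray code, so the $Z+1$ successive bit words of $p$ are distinct.

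Let $R$ be a large square and $R_n=R^{N+2-n}$. Define
$$\lambda_{2j-1}=y_j,\qquad \lambda_{2j}=\sum_{x\text{ in layer }j}\big(1+\eta^2(Z-x)\big)u_x,\qquad \tau=\sum_{\ell=1}^{2K}\Gamma_\ell\lambda_\ell.$$
Here $\Gamma_{2j}=R_n^2R^{-1/2}$ and $\Gamma_{2j+1}=R_n^2R^{-3/2}$, where $n$ is the last switch of layer $j$, and $n=0$ for $j=0$.

At each vertex of $Q$ the first nonzero $\lambda_\ell$ is positive. So for large $R$, the function $\tau$ orders the vertices lexicographically by $(\lambda_1,\dots,\lambda_{2K})$. Its value at a vertex is a half-integer power of $R$, up to a factor that stays bounded above and below as $R$ grows. The *zone* of switch $n$ is the interval $R_n^2/10\le\tau\le10R_n^2$. Its *wide zone* is defined with 20 in place of 10.

A polygon $r$ of symbol $p$ has two new variables and $M+1$ *sides*
$$i\,\alpha_r+(M-i)\,\beta_r\ge D\big(i(M-i)+\rho\big),\qquad i=0,\dots,M.\tag{2}$$
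List $0$, the switches that flip $r$, and $N+1$. For consecutive entries $n<n'$ of this list, let $e\in\{0,1\}$ be the bit of $r$ between them, and let $\gamma=R_{n'}+\tau/R_n$. Add the *gates*
$$\alpha_r\ge m_p-D\big((1+e)\gamma+\rho\big),\qquad \beta_r\ge m_p-D\big((2-e)\gamma+\rho\big).\tag{3}$$
Also relax each inequality of $Q$ by $D\rho$. Throughout, $D>0$ is small, and every inequality has its own generic number $\rho\in(0,1/4)$. The result is a simple polyhedron $P_D$. The parameters are chosen in the order $\eta$, $\rho$, $R$, $D$.

Sides $i$ and $i+1$ meet where $\alpha_r-\beta_r$ is within $D/4$ of $D(M-2i-1)$. So the sides occur in order, and the sides $1,\dots,M-1$ lie in the strip $|\alpha_r-\beta_r|<DM$.

Let $A_r(\tau)$ and $B_r(\tau)$ be the minima of $(1+e)\gamma$ and of $(2-e)\gamma$ over the gates of $r$. For $\tau>0$ they have two properties.

**(G1)** Outside the zones of the switches that flip $r$, we have $|B_r-A_r|\ge R$, and the sign of $B_r-A_r$ is determined by the current bit. Indeed, every other $\gamma$ of $r$ is more than four times the current one.

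**(G2)** In the wide zone of a switch $n$ that flips $r$, we have $A_r\ge R_n/20$, while $A_{r'},B_{r'}\le42R_n/R$ for all $r'\ne r$.

## 4 Proof of Correctness

### 4.1 The edges of $C$ and $Q$

Two extreme rays of a cone are *neighbors* if they span a two-dimensional face. We often use the following fact: if $w$ and $u-w$ lie in a cone, then every face containing $u$ contains $w$.

**Lemma 3.** *For every $x$:*

1. *$C_{x+1}$ is the face $u_x=0$ of $C_x$.*
2. *$e_x$ and the vectors $e_\nu$ with $\nu$ near $x$ span a face of $C_x$.*
3. *The last nonzero coordinate of a nonzero vector of $C_x$ is positive.*
4. *Let $u$ span an extreme ray of $C_x$, with $\|u\|_\infty=1$, and suppose $u$ is not a unit vector. Then all its coordinates are at least $-Z^6\varepsilon_x$, and those that are not far from $x$ are at most $Z^6\varepsilon_x$.*

*Proof.* We use downward induction, and write $\varepsilon,\delta,g_\phi$ for $\varepsilon_x,\delta_x,g_{x,\phi}$. Every $u\in C_{x+1}+\mathbb R_+a_x$ has the form
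$$u=ta_x+\sum_{\nu\text{ near}}b_\nu e_\nu+\zeta,\qquad t,b_\nu\ge0,\tag{4}$$
where $\zeta$ is a nonnegative combination of the remaining extreme rays of $C_{x+1}$. Let $\xi$ be the sum of the far coordinates of $\zeta$. By part 4 for $x+1$, each of these rays, scaled to norm 1, has far sum at least $1/2$. Hence $\xi>0$ unless $\zeta=0$, and
$$|\zeta_\nu|\le Z^{-13}\delta\xi\quad(\nu\text{ near}),\qquad \zeta_z\ge-Z^{-13}\delta\xi\quad(z\text{ far}).\tag{5}$$
It follows that $0\le g_\phi(\zeta)\le2\varepsilon\xi$. So the new inequalities hold on $C_{x+1}$, which proves part 1.

We have $e_x=a_x+\theta\sum_\phi e_\phi\in C_x$. On the face $\xi=0$, the inequalities $g_\phi\ge0$ make all coordinates nonnegative. This proves part 2, and part 3 when $\zeta=0$. If $\zeta\ne0$, the last nonzero coordinate of $u$ is that of $\zeta$.

For part 4, note that $m_p(a_x)\ge-\theta Z$ and $g_\phi(a_x)=-\theta$. This gives:

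$(*)$ If $u=ta_x+be_\nu+v\in C_x$ with $v\in C_{x+1}$, $\nu$ near $x$, and $b>\theta Zt$, then a small multiple of $e_\nu$ can be subtracted from $u$ within $C_x$.

Let $u$ be as in part 4, written as in (4). If $t=0$, induction applies. Otherwise $(*)$ gives $b_\nu\le\theta Zt$ for all $\nu$. If $b_\phi>0$ for all $\phi\in F(x)$, we could subtract a small multiple of $e_x$, because $g_\phi(e_x)=0$ and $m_p(u)>0$ for $p\notin S_x$. So some $b_\phi$ is zero, and $g_\phi(u)\ge0$ yields $\theta t\le2\varepsilon\xi$. The coordinates of $u$ that are not far therefore have absolute value at most $3Z^4\varepsilon\xi$. Since $\xi\le Z$, this and (5) prove the claim. ∎

For $x$ in layer $j$ define
$$G_x(u)=\sum_{\nu\text{ in layer }j}(\nu-x)\,u_\nu+U_{j+1}.$$
The next lemma is the only place where (L) is used.

**Lemma 4.** *Let $x$ be in layer $j$, and let $w$ be a neighbor of $e_x$ in $C$ that vanishes on the earlier layers. Then $w$ is a multiple of $e_\nu$ with $\nu$ near $x$, or $G_x(w)<0$.*

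*Proof.* *Case 1: $w\in C_x$.* Write $w$ as in (4) and regroup:
$$w=te_x+\sum_{\nu\text{ near}}b'_\nu e_\nu+\zeta',\qquad \zeta'=\zeta-\sum_{\phi\in F(x)}g_\phi(\zeta)e_\phi.$$
Here $b'_\phi=g_\phi(w)\ge0$ for $\phi\in F(x)$, and $b'_\nu=b_\nu$ otherwise.

Let $p\in S_x$. If $p\notin S_{\varphi(x,z)}$, then $p\notin S_z$. So every term $-\varepsilon\zeta_z$ in $m_p(\zeta')$ is accompanied by a term $\zeta_z$, and (5) gives
$$m_p(\zeta')\ge-2Z\delta\xi.$$

Suppose some $b'_\nu$ exceeds $2Z\delta\xi$. Then every $g_\phi$ and $m_p$ that is positive at $e_\nu$ is positive at $e_x+w$. Also $e_x+w$ has a representation (4) with a positive coefficient of $e_\nu$. Thus $e_\nu$ lies in the face spanned by $e_x$ and $w$, and $w$ is a multiple of $e_\nu$.

Otherwise $\xi>0$, since $w$ is not a multiple of $e_x$. As $\sum_\phi g_\phi(\zeta)\ge\varepsilon\xi$, we get
$$G_x(w)\le3Z^3\delta\xi-\varepsilon\xi<0.$$

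*Case 2: $w\in C_{x'}\setminus C_{x'+1}$ for some $x'<x$ in layer $j$.* Use downward induction on $x'$. The tangent cone of $C_{x'+1}$ at $e_x$ is generated by $\pm e_x$ and the neighbors of $e_x$. So for large $T$,
$$w+Te_x=ta_{x'}+\sum_{\nu\text{ near }x}b_\nu e_\nu+v,$$
with $t>0$, $b_\nu\ge0$, $v\in C_{x'+1}$ and $G_x(v)\le0$. None of these $e_\nu$ lies in the face spanned by $e_x$ and $w$, so $(*)$ for $x'$ gives $b_\nu\le\theta Zt$. Since $G_x(a_{x'})\le-1$, we obtain $G_x(w)\le-t+\theta Z^3t<0$. ∎

**Lemma 5.** *Let $x$ be in layer $j$. Then $\tau$ strictly increases along every edge of $Q$ that leaves $v_x^+$ or $v_x^-$, except for the edges*
$$v_x^+\to v_\nu^+,\qquad v_x^+\to v_x^-,\qquad v_x^-\to v_\nu^-,\qquad v_x^-\to v_\phi^+,$$
*where $\nu>x$ is in layer $j$ and $\phi\in F(x)$.*

We call the listed edges *regular*.

*Proof.* At both vertices, $y_i$ is at its lower bound for $i<j$ and at its upper bound for $i>j$. An edge either moves one $y_i$ to its other bound, or keeps all these choices and replaces $e_x$ by a neighbor $w$.

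Moving $y_i$ with $i<j$ makes an earlier $\lambda_\ell$ positive. Moving $y_i$ with $i>j$ lowers the sum in (1), so after rescaling the leading $\lambda_\ell$ grows. If $w$ meets an earlier layer, an earlier $\lambda_\ell$ becomes the leading one. In all these cases $\tau$ increases. So let $w$ vanish on the earlier layers.

At $v_x^+$, the rescaled value of $\lambda_{2j-1}$ at the other endpoint is proportional to
$$\frac{y_j}{y_j+\eta^2U_j+O(\eta^4)},\qquad y_j=U_j+\eta U_{>j}.$$
This exceeds the value $1/(1+\eta^2)$ at $v_x^+$ whenever $U_{>j}(w)>0$. By Lemma 3, that holds unless $w$ is a multiple of a unit vector of layer $j$. Among the vertices $v_\nu^+$ of layer $j$, the value $\lambda_{2j}$ decides, and it decreases with $\nu$.

At $v_x^-$, the sum in (1) at the other endpoint is $\eta^{4j}(U_j+\eta^2U_{j+1}+O(\eta^3))$ before rescaling. So the change in $\lambda_{2j}$ has the sign of
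$$\lambda_{2j}(w)-\big(1+\eta^2(Z-x)\big)\big(U_j+\eta^2U_{j+1}+O(\eta^3)\big)=-\eta^2G_x(w)+O(\eta^3).$$
Now apply Lemma 4. ∎

### 4.2 Monotone paths in $P_D$

Write the inequalities of $P_D$ as
$$f_i+D(c_i+c_i'\tau)\ge0.$$
The affine functions $f_i$ do not depend on $R$ or $D$, and $c_i,c'_i$ are Laurent polynomials in $R$. For $D=0$ we obtain the product of $Q$ with an orthant. We identify $Q$ with the face on which $\alpha_r=\beta_r=m_p$ for all polygons.

For small $D>0$ the combinatorial type of $P_D$ is constant. At a vertex, each $\alpha_r$ and $\beta_r$ occurs in a tight gate or side. So as $D\to0$ the vertex tends to a point of $Q$, which we call its *limit*.

For a face $E$ of $P_D$, let $V(E)$ be the affine space on which the $f_i$ of all inequalities tight on $E$ vanish. It contains the limits of the vertices of $E$. The terms $Dc'_i\tau$ change the constraint matrix by rank one, so there are two cases.

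- **Ordinary:** $\dim V(E)=\dim E$.
- **Critical:** $\dim V(E)=\dim E+1$, and $\tau$ is not constant on $V(E)$. A relation $\sum w_if_i=0$ then forces $\tau=-\sum w_ic_i/\sum w_ic'_i$ on all of $E$.

A positive critical value is an integer power of $R$, up to a bounded factor. So it is far from the values of $\tau$ at the vertices of $Q$. Consequently:

- an ordinary vertex tends to a vertex of $Q$;
- a critical vertex tends to an interior point of an edge of $Q$, and its space $V$ is the line of that edge;
- an edge of $P_D$ with distinct limits tends to part of an edge of $Q$, or to a segment that crosses a 2-face of $Q$ at a critical value of $\tau$.

We now choose the objective. Let $\sigma_j=U_j+\eta U_{>j}-y_j\ge0$. Use as coordinates, in this order, the $u_x$ of layer 1, then $\sigma_1$, the $u_x$ of layer 2, then $\sigma_2$, and so on. By Lemma 3, the last nonzero coordinate of every point of $Q$ is positive.

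The limit segments above have finitely many directions. Choose a linear function $\psi$ whose sign on each of them is the sign of its last nonzero coordinate. The objective is
$$\tau+\omega\psi+\omega^2\sum_r(\alpha_r+\beta_r),$$
with a small $\omega>0$ chosen before $D$. Once $D$ is fixed, perturb it to be nonconstant on every edge. It increases along all unbounded edges. Along a monotone path, $(\tau,\psi)$ decreases lexicographically whenever the limit changes.

Start at a vertex with limit $v_1^+$. Such a vertex is found by minimizing a linear function that singles out $v_1^+$ for $D=0$. Fix any monotone path from there to the optimum. Its limits form a polygonal *walk* in $Q$, which ends at a minimum of $\tau$.

**Lemma 6.** *For every layer $j$ there are an index $x_j$ in that layer and a round of that layer such that the walk runs along the edge $v_{x_j}^+v_{x_j}^-$ through all wide zones of the round.*

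*Proof.* We show that every limit lies on a regular edge. By Lemma 5, this property is kept by moves along edges of $Q$.

Consider a move across a 2-face. It starts at a critical value, and hence inside a regular edge $v\to v'$ of type $v_x^+\to v_x^-$ or $v_x^-\to v_\phi^+$. Let $v''$ be the other neighbor of $v$ in the 2-face. The direction of the move is
$$(v''-v)+t(v'-v),$$
where $t$ has the sign of $\tau(v'')-\tau(v)$.

The last nonzero coordinate of $v'$ comes after all nonzero coordinates of $v$. So if $t>0$, the last nonzero coordinate of the direction is positive. Then $\psi$ increases, which is impossible. Hence $v\to v''$ is regular too. By Lemma 3, the 2-face is then a triangle of regular edges, or a quadrilateral $v_x^+v_\nu^+v_\nu^-v_x^-$ with $\nu>x$. So the move ends on a regular edge.

The only regular edges that meet the range of $\tau$ occupied by the rounds of layer $j$ are the edges $v_x^+v_x^-$ of that layer. Every change of edge in this range increases $x$. There are thus fewer than $|\mathcal L_j|$ changes, and one of the $|\mathcal L_j|$ rounds has none. ∎

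Call a face of $P_D$ *$r$-free* if no side of polygon $r$ is tight on all of it. On an $r$-free vertex or bounded edge, both $\alpha_r$ and $\beta_r$ must have a tight gate. Therefore
$$\big|\alpha_r-\beta_r-D(B_r-A_r)\big|<D\tag{6}$$
on that face.

**Lemma 7.** *Let $r$ be a polygon of $p$, and let $E$ be a bounded $r$-free edge with $m_p=0$ at both limits. Then $E$ does not meet the zone of any switch that flips $r$.*

*Proof.* First let $E'$ be an $r$-free vertex or bounded edge such that $m_p$ vanishes on $V(E')$. We claim that $E'$ avoids the wide zone of any switch $n$ that flips $r$.

The function $m_p$ is a linear combination of the $f_i$ defining $V(E')$. The only ones that involve $\alpha_r$ or $\beta_r$ are $\alpha_r-m_p$ and $\beta_r-m_p$, and these cannot contribute. The remaining coefficients are bounded independently of $R$ and $D$. At a point of $E'$ in the wide zone, (G2) therefore gives $m_p=O(DR_n/R)$. The tight gate then gives $\alpha_r\le m_p-DR_n/20<0$. This contradicts (2) for $i=M$, and proves the claim.

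Now suppose that $E$ meets the zone. By the claim, $m_p$ does not vanish on $V(E)$.

- If $E$ is ordinary, its two limits coincide. Its direction tends to that of the line $V(E)$, along which $\alpha_r=\beta_r=m_p$ is not constant.
- If $E$ is critical, then $\tau$ and $\alpha_r-\beta_r$ are constant on $E$.

In both cases $E$ lies in the wide zone, and one endpoint maximizes both $\alpha_r$ and $\beta_r$ on $E$. That endpoint is $r$-free. Its space $V$ is either its limit, or the line of an edge of $Q$ on which $m_p\ge0$ has an interior zero. So $m_p$ vanishes on this space, which contradicts the claim. ∎

### 4.3 Proof of Theorem 2

A *visit* of $p$ is a subpath $z_a,\dots,z_b$ with the following properties:

- $m_p=0$ at the limits of all its vertices;
- $m_p>0$ at the limits of $z_{a-1}$ and $z_{b+1}$;
- it passes through the whole zone of some switch of $p$, starting above it and ending below it.

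**Lemma 8.** *During a visit of $p$, at least $M-1$ sides of some polygon of $p$ become tight.*

*Proof.* A value of $\tau$ outside the zones of the switches of $p$ has one current bit word. To a value inside such a zone assign two words, those before and after the switch. In this way $z_a$ and $z_b$ each determine a vertex or an edge of the cube $\{0,1\}^h$. A whole zone lies between them and no word repeats, so these two faces are disjoint. Disjoint faces of a cube are separated by a coordinate. Let $r$ be the corresponding polygon.

The edges $z_{a-1}z_a$ and $z_bz_{b+1}$ are $r$-free, because $\alpha_r$ and $\beta_r$ stay bounded away from zero at their outer endpoints. By (6) and (G1), $\alpha_r-\beta_r$ is above $DM$ at one end of the visit and below $-DM$ at the other.

By Lemma 7, (6) and (G1), no $r$-free edge of the visit meets the strip $|\alpha_r-\beta_r|<DM$. So $(\alpha_r,\beta_r)$ crosses this strip along the boundary of the polygon, and each of the sides $1,\dots,M-1$ becomes tight. ∎

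**Proof of Theorem 2.** Obtain $P$ from $P_D$ by adding an upper bound on $\sum_r(\alpha_r+\beta_r)$ that exceeds its value at every vertex. Then $P$ is a simple polytope, and our monotone paths are unchanged.

*Length of the path.* The sets $S_{x_1},\dots,S_{x_K}$ from Lemma 6 are distinct. So the $k$ zero-one sequences recording whether $p\in S_{x_j}$ change value at least $K-1$ times in total. Hence they contain at least $(K-1)/2-k$ runs of ones with a zero on each side.

By Lemma 6, each such run yields a visit of its symbol, and different runs of one symbol yield disjoint visits. In a simple polytope, one step makes exactly one new inequality tight. By Lemma 8, the path has at least
$$\big((K-1)/2-k\big)(M-1)$$
steps. This proves part 3.

*Number of rows.* The polytope $Q$ needs at most $3kZ+2K$ inequalities. There are $2(kZ+kh)$ gates and $kh(M+1)$ sides. Since $kZ=984312^L$ and $h=O(L)$, part 1 follows.

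*Length of the matrix.* Call a rational number *short* if it has $(2^L\log M)^{O(1)}$ bits. The dimension is $d=2^{O(L)}$, so determinants of order at most $d+1$ with short entries are short.

In Step 2, an inequality $f(u)\ge0$ of $C_{x+1}$ becomes $f(u-u_xa_x)\ge0$. So the coefficients describing $C$ are polynomials in $1/Z$ of degree $O(Z)$, with integer coefficients of size $Z^{O(Z)}$. They are short.

Let $n$ be the number of rows. Simplicity requires at most $n^{d+1}$ determinants to be nonzero. Each is an affine function of the numbers $\rho$ that is not identically zero. Hence some choice of the $\rho$ on a grid of mesh $n^{-O(d)}$ keeps all of them nonzero as functions of $R$ and $D$.

Consider the remaining parameters: $\eta$, $\sqrt R$, the ratio of consecutive coefficients of $\psi$, $\omega$ and $D$. Each has to be so small or so large that finitely many polynomials in it take their limiting signs. These polynomials are formed from boundedly many such determinants, so they have degree $2^{O(L)}$ and short coefficients. By Cauchy's bound on roots, each parameter in turn can be chosen short.

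Eliminate one variable using the equation in (1), and clear denominators row by row. The rows other than (2) have total length $(2^L\log M)^{O(1)}$. Each row (2) has at most two nonzero entries, both at most $M$. This proves part 2. ∎

**Remark.** Our argument needs monotonicity. The polytope $Q$ has edges that skip many layers, and Lemmas 5 and 6 only show that a monotone path cannot reach them. We therefore prove nothing about the undirected diameter of two-commodity flow polytopes.

The exponent $\epsilon$ is small, and we have not tried to optimize it. The method cannot go beyond a quadratic bound, since it charges at most $M$ steps to each visit and spends new inequalities on each switch. It does not decide whether two-commodity flow polytopes have polynomial monotone diameter.
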